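\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\title{\bf Weak Type Estimates for Heat Flows:\\ Dunkl Operators and Nonnegative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\bP{\mathbf{P}}
\def\bE{\mathbf{E}}
\def\1{\mathbf{1}}
\def\d{\textup{d}}
\def\<{\langle}
\def\>{\rangle}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\fm{\mathfrak{m}}
\def\fR{\mathfrak{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We study how the weak type $(1,1)$ constants of heat maximal functions and vertical Littlewood--Paley square functions depend on the dimension. For Dunkl heat flows, both constants are bounded by an absolute constant, for every root system, when the nonzero multiplicities are at least $1$. Multiplicities larger than $1/2$ are allowed, with a constant depending only on the smallest one. In contrast to the $L^p$ theory, such a bound cannot be derived from nonnegative curvature. Under the curvature-dimension condition $\mathrm{RCD}(0,N)$, the worst constants have the exact orders $\log N$ and $\sqrt{\log N}$, and both orders are attained by Neumann heat flows of convex domains in $\R^N$.
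\end{abstract}

\section{Introduction and main results}

We begin with the notation of Dunkl theory, for which we refer to \cite{Dunkl,Rosler03}, and then state the results. Throughout, $C$ and $c$ denote positive absolute constants.

Let $\fR$ be a root system in $\R^d$ with $|\alpha|^2=2$ for all $\alpha\in\fR$. Let $\fR_+$ be a positive subsystem, $r_\alpha$ the reflection in $\alpha^\perp$, and $\kappa\ge0$ a multiplicity function. Sums and products over $\alpha$ run over $\fR_+$. Put $\gamma=\sum_\alpha\kappa_\alpha$ and
$$w_\kappa(x)=\prod_\alpha|\<\alpha,x\>|^{2\kappa_\alpha},\qquad \d\mu_\kappa=w_\kappa\,\d x .$$
The Dunkl Laplacian and its carr\'e du champ are
\begin{align*}
\Delta_\kappa f(x)&=\Delta f(x)+2\sum_\alpha\kappa_\alpha\Big(\frac{\<\alpha,\nabla f(x)\>}{\<\alpha,x\>}-\frac{f(x)-f(r_\alpha x)}{\<\alpha,x\>^2}\Big),\\
\Gamma(f)(x)&=|\nabla f(x)|^2+\sum_\alpha\kappa_\alpha\frac{(f(x)-f(r_\alpha x))^2}{\<\alpha,x\>^2}.
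\end{align*}
The heat flow $H_\kappa(t)=e^{t\Delta_\kappa}$ is a symmetric Markov semigroup on $L^2(\mu_\kappa)$ and preserves the Schwartz space. By R\"osler's theorems \cite{Rosler98,Rosler99}, its kernel is
\begin{equation}\label{kernel}
h_\kappa(t,x,y)=c_\kappa t^{-\gamma-d/2}\int e^{-(|x|^2+|y|^2-2\<x,\eta\>)/4t}\,\d\nu_y(\eta),
\end{equation}
where $\nu_y$ is a probability measure on $\{|\eta|\le|y|\}$. We consider the maximal function $H^*f=\sup_{t>0}|H_\kappa(t)f|$ and the square functions
$$g_\nabla(f)=\Big(\int_0^\infty|\nabla H_\kappa(t)f|^2\,\d t\Big)^{1/2},\qquad g_\Gamma(f)=\Big(\int_0^\infty\Gamma(H_\kappa(t)f)\,\d t\Big)^{1/2}.$$
For such an operator $T$, let $\|T\|_{1,\infty}$ be the least $A$ with $\mu_\kappa\{Tf>\lambda\}\le A\|f\|_1/\lambda$ for all $f\in L^1(\mu_\kappa)$ and $\lambda>0$. The notation $H^*$, $g_\nabla$, $\|\cdot\|_{1,\infty}$ is also used for the heat flow of any other space.

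Let $\kappa_*$ be the smallest nonzero value of $\kappa$, with $\kappa_*=\infty$ if there is none, and put $\varepsilon_\kappa=1-1/(2\kappa_*)$.

\begin{theorem}\label{main1}
For every $d$, every root system and every $\kappa$ with $\kappa_*>1/2$,
$$\|H^*\|_{1,\infty}\le\frac{C}{\varepsilon_\kappa^2},\qquad\|g_\nabla\|_{1,\infty}\le\frac C{\varepsilon_\kappa},\qquad\|g_\Gamma\|_{1,\infty}\le\frac{C\sqrt{1+|\fR_+|}}{\varepsilon_\kappa}.$$
In particular, the first two bounds are absolute constants when $\kappa_*\ge1$.
\end{theorem}

Dimension-free estimates for heat flows are usually derived from the Markov property and a Bakry--\'Emery curvature bound. The second theorem determines exactly what curvature gives at $p=1$. Recall that the $\mathrm{RCD}(0,N)$ spaces include complete $N$-manifolds with nonnegative Ricci curvature and convex bodies in $\R^N$. In the latter case the heat flow is the Neumann one.

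\begin{theorem}\label{main2}
Let $N\ge2$ be an integer. On every $\mathrm{RCD}(0,N)$ space,
$$\|H^*\|_{1,\infty}\le C\log N,\qquad\|g_\nabla\|_{1,\infty}\le C\sqrt{\log N}.$$
For every sufficiently large $N$, there is a bounded convex domain in $\R^N$ whose Neumann heat flow satisfies
$$\|H^*\|_{1,\infty}\ge c\log N,\qquad\|g_\nabla\|_{1,\infty}\ge c\sqrt{\log N}.$$
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] Theorem \ref{main1} does not cover $0<\kappa_*\le1/2$, where the Hardy inequality \eqref{hardy} below fails. In that range, \eqref{kernel}, Proposition \ref{upper} and Lemma \ref{entropy} give the three bounds with $\varepsilon_\kappa^{-2}$ replaced by $\log(2+d+2\gamma)$. We do not know whether this logarithm can be removed.
\item[(ii)] No invariance is assumed of $f$, and $\kappa$ may vanish on some or all of the roots. The factor in the bound for $g_\Gamma$ depends only on $|\fR_+|$, as in the $L^p$ theorem of \cite{LZ} for $1<p\le2$.
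\end{itemize}
\end{remark}

For $p>1$, Stein's maximal theorem \cite{Stein} is dimension-free for every symmetric Markov semigroup. Li and Zhao \cite{LZ} used it to bound $g_\Gamma$ on $L^p(\mu_\kappa)$ for $1<p\le2$. They treated $p\ge2$ for the group $\mathbb Z_2^d$ by means of a curvature inequality. H. Li \cite{Li} proved the weak type $(1,1)$ of $g_\Gamma$ with a constant depending on the dimension. The question of dimension-free weak type bounds for maximal functions goes back to Stein and Str\"omberg \cite{SS}. Recently, Spector and Stockdale \cite{SpSt} obtained $O(\log d)$ for the heat maximal function on $\R^d$. The upper bound in Theorem \ref{main2} has the same order, so the main point of that theorem is the lower bound. Dimension-free weak type bounds are known for Euclidean and Dunkl Riesz transforms \cite{OSS,Muk}, and for the Poisson square function on every complete manifold \cite{LLL}. Theorem \ref{main2} shows that the last result has no analogue for the heat square function, even under nonnegative curvature.

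The proof of Theorem \ref{main1} rests on a consequence of \eqref{kernel}: for $f\ge0$, the function $\log H_\kappa(t)f(x)+|x|^2/4t$ is convex in $x$. Doob's inequality controls a solution along a Brownian path, whereas $H^*$ concerns a fixed point. We use the convexity to pass from one to the other, through a branching Brownian motion. The idea of perturbing the drift of a tilted Brownian motion and then using log-semiconvexity is due to Eldan and Lee \cite{EL}. The tilted law is a version of the spine construction of \cite{LPP}, and the capacity arguments follow \cite{Lyons,BPP}. The lower bounds in Theorem \ref{main2} use the delayed release of mass from Ornstein's counterexample \cite{Orn} (see also \cite{Tao}), which we realize inside a convex domain.

Theorems \ref{main1} and \ref{main2} are proved in Sections 2 and 3. Section 2 relies on two propositions about branching Brownian motion, whose proofs occupy Sections 4 and 5.

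\section{Weak type boundedness for Dunkl heat flows}

By approximation and Fatou's lemma, it suffices to consider $0\le f\in C_c^\infty(\R^d)$ with $f\not\equiv0$. For $u\ge0$ and $s>0$, write $u_\alpha=u\circ r_\alpha$ and
$$\cD_s(u)=\frac{|\nabla u|^2}{(s+u)^2}+\sum_\alpha\frac{\kappa_\alpha(u-u_\alpha)^2}{\<\alpha,x\>^2(s+u)(s+u_\alpha)}.$$

\begin{lemma}\label{entropy}
Let $u=H_\kappa(t)f$ and $A=\|H^*\|_{1,\infty}$. Then
\begin{equation}\label{diss}
\int_0^T\!\!\int\cD_s(u)\,\d\mu_\kappa\d t\le\int\log\Big(1+\frac{u(T)}s\Big)\d\mu_\kappa\le\frac{\|f\|_1}s .
\end{equation}
Moreover, $\|g_\nabla\|_{1,\infty}\le C\sqrt A$ and $\|g_\Gamma\|_{1,\infty}\le C\sqrt{(1+|\fR_+|)A}$. The assertions not involving $\fR$ also hold for diffusion heat flows, without the sum in $\cD_s$.
\end{lemma}
\begin{proof}
Integration by parts gives $\frac{\d}{\d t}\int\log(1+u/s)\,\d\mu_\kappa=\int\cD_s(u)\,\d\mu_\kappa$, which yields \eqref{diss}. On $\{H^*f\le s\}$ we have $|\nabla u|^2\le4s^2\cD_s(u)$. Hence
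$$\mu_\kappa\{g_\nabla(f)>\lambda\}\le\big(A/s+4s/\lambda^2\big)\|f\|_1,$$
and we take $s=\lambda\sqrt A$. For $g_\Gamma$, discard also the $|\fR_+|$ reflections of $\{H^*f>s\}$ and optimize in $s$ again.
\end{proof}

Let $P_t=e^{t\Delta/2}$. The dyadic subintervals of an interval $I_0$ of generations $0,\dots,J$ form a tree. Its leaves are denoted by $a$, the left and right halves of a node $I$ by $I'$ and $I''$, and the left endpoint of $I$ by $t_I$. In the associated \emph{branching Brownian motion}, a particle labelled $I$ moves as a standard Brownian motion for time $|I|/2$. It then splits into two independent particles labelled $I'$ and $I''$. A particle labelled by a leaf $a$ moves for time $|a|$ and stops. Thus the process started with label $I$ has duration $|I|$.

Given Borel sets $F_a$, let $q_I(z)$ be the probability that, starting at $z$ with label $I$, some leaf $a$ stops in $F_a$. Then
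\begin{equation}\label{rec}
q_a=P_{|a|}\1_{F_a},\qquad q_I=P_{|I|/2}\,q_I^+,\quad\text{where }q_I^+=q_{I'}+q_{I''}-q_{I'}q_{I''}.
\end{equation}
Generation $j$ consists of $2^j$ Brownian paths of duration at most $2^{-j}|I|$, and $\sum_j2^{-j/2}\sqrt{j+1}<\infty$. So, if $y$ ranges over all the points visited,
\begin{equation}\label{treemax}
\E\sup_y\<v,y-z\>^2\le C|I||v|^2\quad\text{for every vector }v.
\end{equation}

\begin{proposition}\label{convex}
Let $|I_0|=1$, and let $F_a\subset\R^n$ be nonempty open sets whose complements have positive measure. Suppose that there is a unit vector $\mathbf e$ such that, for all $a$, $D\in\R^n$, $\lambda\ge|D|^2$ and $\beta_1,\beta_2\in(0,1]$,
\begin{equation}\label{C}
z\in F_a\quad\Longrightarrow\quad z+\beta_1D+\lambda\mathbf e\in F_a\ \text{ or }\ z-\beta_2D+\lambda\mathbf e\in F_a.
\end{equation}
Then $P_1\1_{\bigcup_aF_a}\le Cq_{I_0}$.
\end{proposition}

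\begin{proposition}\label{capacity}
Let $F_a\subset\R^n$ be Borel sets of finite measure. Let $\bP$ be the $\sigma$-finite law of a Brownian motion $X$ started from Lebesgue measure. Then
$$\int q_{I_0}\,\d z\le C\,\bP(X_{t_a}\in F_a\text{ for some }a).$$
\end{proposition}

Together, these propositions give the following local estimate.

\begin{lemma}\label{local}
Let $I_0=[iL,(i+1)L)$ with $i\in\{0,1,\dots\}$. Let $\Omega_0,\Omega_1,\Omega_2\subset\R^d$ be open sets with the following property: for $k=0,1$, any branching Brownian motion of duration $r\le L$ started in $\Omega_k$ stays in $\Omega_{k+1}$ with probability at least $1-r/(2L)$. Let $u>0$ be continuous, with $\log u(t,x)+|x|^2/2t$ convex in $x$.

Let $0\le t_0\le iL$. Let $G\ge0$ be smooth on $[t_0,(i+1)L]\times\R^d$, with $G,\partial_tG,\nabla G,\Delta G$ bounded and integrable in $x$, uniformly in $t$. Suppose that $G\ge1$ on $(I_0\times\Omega_2)\cap\{u>1\}$. Then
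$$\Big|\Big\{x\in\Omega_0:\sup_{t\in I_0}u(t,x)>e\Big\}\Big|\le C\Big(\int G(t_0)\,\d x+\iint\big(\partial_tG-\tfrac12\Delta G\big)^+\d x\d t\Big).$$
\end{lemma}
\begin{proof}
It suffices to take the supremum over the times $t_a>0$ of a tree of depth $J$. Put $E_a=\{u(t_a)>e\}$ and $F_a=\Omega_2\cap\{u(t_a)>1\}$, both taken empty if $t_a=0$. Let $p_I(z)$ be the probability that one Brownian path of duration $|I|$, started at $z$, stays in $\Omega_1$ and ends in $\bigcup_{a\subset I}E_a$. By time reversal, $|\Omega_0\cap\bigcup_aE_a|\le2\int p_{I_0}$. Also
$$p_a\le q_a,\qquad p_I\le P_{|I|/2}\min(1,p_{I'}+p_{I''}).$$

Suppose that $t_I>0$, so that $t_I\ge|I|$, and put $\epsilon_I=|I|/t_I+|I|/L\le2$. By convexity, the sets
$$\Big\{(x,y)\in\R^d\times\R:\ \log u\big(t_a,\sqrt{|I|}\,x\big)+\frac{|I|}{t_I}\,y>1\Big\},\qquad a\subset I,$$
satisfy \eqref{C}, with $\mathbf e$ the last coordinate vector. Apply Proposition \ref{convex} at the point $(z/\sqrt{|I|},0)$ with $z\in\Omega_1$. Its left side is at least $p_I(z)/2$. Suppose that a leaf stops in its set. Then it stops in $F_a$, or the process has left $\Omega_2$, or the last coordinate has exceeded $t_I/|I|$. By \eqref{treemax},
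$$p_I\le C_0(q_I+\epsilon_I).$$
This is trivial outside $\Omega_1$. We may assume $C_0\ge1$.

We now show, by induction from the leaves, that $p_I\le3C_0e^{2\epsilon_I}q_I$ whenever $t_I>0$. Note that $\epsilon_{I'},\epsilon_{I''}\le\epsilon_I/2$ and $q_{I'},q_{I''}\le q_I^+$. Where $q_I^+\ge\epsilon_I$, the last display gives $p_{I'}+p_{I''}\le3C_0q_I^+$. Where $q_I^+<\epsilon_I$, we have $q_{I'}+q_{I''}\le(1+\epsilon_I)q_I^+$, and the induction hypothesis applies. Thus $p_I\le C_1q_I$ with $C_1=3C_0e^4$.

If $t_I=0$, induction gives $p_I\le2C_1q_I$. Indeed, either $q_{I'}\ge1/2$, or $q_I^+\ge q_{I'}+q_{I''}/2$.

By Proposition \ref{capacity}, it remains to estimate $\bP(\max_aG(t_a,X_{t_a})\ge1)$. By Duhamel's formula,
$$G(t)\le\tilde G(t):=P_{t-t_0}G(t_0)+\int_{t_0}^tP_{t-s}\big(\partial_sG-\tfrac12\Delta G\big)^+\d s.$$
Along decreasing times, $\tilde G(t_a,X_{t_a})$ is a nonnegative supermartingale. Doob's inequality completes the proof.
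\end{proof}

The weight and the reflections will be controlled through
$$b(x)=\tfrac12\nabla\log w_\kappa=\sum_\alpha\frac{\kappa_\alpha\alpha}{\<\alpha,x\>},\qquad W(x)=\sum_\alpha\frac{\kappa_\alpha^2}{\<\alpha,x\>^2}.$$
The off-diagonal terms of $|b|^2$ cancel by Dunkl's identity \cite{Dunkl}:
$$\sum_{\alpha\ne\beta}\frac{\kappa_\alpha\kappa_\beta\<\alpha,\beta\>}{\<\alpha,x\>\<\beta,x\>}=0.$$
Hence $|b|^2=2W$.

\begin{lemma}\label{weights}
Let $1/2<\kappa_*<\infty$. For every Schwartz function $g$,
\begin{equation}\label{hardy}
\int Wg^2\,\d\mu_\kappa\le\frac1{2\varepsilon_\kappa^2}\int|\nabla g|^2\,\d\mu_\kappa .
\end{equation}
Both $\Phi=\log w_\kappa$ and $\Phi=\log W$ satisfy $|\nabla\Phi|^2+|\Delta\Phi|\le CW$. Along a branching Brownian motion of duration $r$ started at $z$, both stay within $2$ of their initial values with probability at least $1-CrW(z)$.
\end{lemma}
\begin{proof}
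We have
$$\operatorname{div}(w_\kappa b)=w_\kappa\Big(4W-2\sum_\alpha\frac{\kappa_\alpha}{\<\alpha,x\>^2}\Big)\ge4\varepsilon_\kappa Ww_\kappa.$$
Since $\kappa_*>1/2$, the field $w_\kappa b$ is continuous and has locally integrable derivatives. Integration by parts and the Cauchy--Schwarz inequality give \eqref{hardy}. The derivative bounds follow by differentiation from $|b|^2=2W$ and $\sum_{\kappa_\alpha>0}\<\alpha,x\>^{-2}\le4W$.

For the last assertion, let $\rho_0=\sup_y|\<b(z),y-z\>|$ and $\rho_\alpha=\sup_y|\<\alpha,y-z\>/\<\alpha,z\>|$. By \eqref{treemax}, the variable $\rho_0^2+\sum\kappa_\alpha\rho_\alpha^2$ has mean at most $CrW(z)$. Suppose that it is at most $1/8$. Then $\rho_\alpha\le1/2$ whenever $\kappa_\alpha>0$, so $W$ changes by a factor of at most $4$. Also $\log w_\kappa$ changes by at most $2\rho_0+2\sum\kappa_\alpha\rho_\alpha^2\le2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
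Let $u(t)=H_\kappa(t/2)f$, $g=u/(1+u)$ and $\cD=\cD_1(u)$. By \eqref{kernel}, $u$ has the convexity required in Lemma \ref{local}. Since $|\nabla g|^2\le\cD$, \eqref{diss} and \eqref{hardy} give
\begin{equation}\label{total}
\int_0^\infty\!\!\int(\cD+Wg^2)\,\d\mu_\kappa\d t\le C\varepsilon_\kappa^{-2}\|f\|_1.
\end{equation}
Write $g^2=\phi(u)$, so that $\phi'(u)=2g/(1+u)^2$ and $|\phi''(u)|\le C/(1+u)^2$. Then
$$\big(\partial_t-\tfrac12\Delta\big)g^2=\phi'(u)\Big(\<b,\nabla u\>+\sum_\alpha\kappa_\alpha\frac{u_\alpha-u}{\<\alpha,x\>^2}\Big)-\tfrac12\phi''(u)|\nabla u|^2\le C(\cD+Wg^2).$$
For the terms with $\delta=(u_\alpha-u)/(1+u)>0$, we used $2g\delta\le g^2+4\delta^2/(1+\delta)$ and $\sum\kappa_\alpha\<\alpha,x\>^{-2}\le2W$. If $\kappa\equiv0$, apply Lemma \ref{local} with $\Omega_k=\R^d$, $i=0$ and $G=4g^2$, and let $L\to\infty$.

Otherwise, for $m,l\in\mathbb Z$ and $k=0,1,2,3$, let
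$$\Omega_k=\{|\log W-m|<1+2k,\ |\log w_\kappa-l|<1+2k\},\qquad L=ce^{-m}.$$
By Lemma \ref{weights}, the hypothesis on $\Omega_0,\Omega_1,\Omega_2$ holds if $c$ is small. For $i\ge0$, choose a product $\zeta$ of smooth cut-off functions of $\log W$, $\log w_\kappa$ and $t/L$. We require that $\zeta=1$ on $I_0\times\Omega_2$ and that $\zeta=0$ outside $[(i-1)L,(i+2)L]\times\Omega_3$. By Lemma \ref{weights}, $|\partial_t\zeta|+|\nabla\zeta|^2+|\Delta\zeta|\le CW$. Hence $G=4\zeta g^2$ satisfies
$$\big(\partial_tG-\tfrac12\Delta G\big)^+\le C(\cD+Wg^2)\1_{\operatorname{supp}\zeta}.$$
Take $t_0=0$. Then $G(0)\le4f\1_{\Omega_3}$ if $i=0$, and $G(0)=0$ if $i\ge1$.

Apply Lemma \ref{local}, multiply by $e^l$, and sum over $m,l,i$. The supports of the cut-offs have bounded overlap, and $w_\kappa$ is comparable to $e^l$ on $\Omega_3$. So \eqref{total} gives $\mu_\kappa\{H^*f>e\}\le C\varepsilon_\kappa^{-2}\|f\|_1$. Homogeneity and Lemma \ref{entropy} finish the proof.
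\end{proof}

\section{Weak type boundedness under nonnegative curvature}

On an $\mathrm{RCD}(0,N)$ space, the Li--Yau inequality \cite{LY,Jiang} implies that $t^{N/2}H(t)f$ is nondecreasing in $t$ for $f\ge0$. So the upper bounds in Theorem \ref{main2} follow from Lemma \ref{entropy} and the next result.

\begin{proposition}\label{upper}
Let $H(t)$ be a conservative symmetric Markov semigroup given by kernels on a $\sigma$-finite space with measure $\mu$. Let $N\ge2$, and suppose that $t^{N/2}H(t)f$ is nondecreasing for all $f\ge0$. Then $\|H^*\|_{1,\infty}\le C\log N$.
\end{proposition}
\begin{proof}
Let $f\ge0$, $t_i=e^{i/N}$ and $I_i=[t_i,t_{i+1})$. Since $H^*f\le\sqrt e\sup_iH(t_i)f$, it suffices to bound $m=\sum\mu(E_i)$ for finitely many disjoint sets $E_i\subset\{H(t_i)f>1\}$. Put
$$\sigma_t=\sum_i\frac{\1_{I_i}(t)}{|I_i|}\1_{E_i},\qquad\psi(t)=\int H(|t-s|)\sigma_s\,\d s,\qquad\cE=\int\<\psi(t),\sigma_t\>\,\d t.$$
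For a scalar kernel $e^{-\lambda|t-s|}$, the corresponding quantities satisfy $|\psi(0)|^2\le\cE$ and $\int_\R(|\psi'|^2+\lambda^2|\psi|^2)=2\lambda\cE$. By the spectral theorem,
$$\|\psi(0)\|_2^2+\iint\frac{\|\psi(t)-\psi(s)\|_2^2}{|t-s|^2}\,\d s\d t+\int_0^\infty\|\psi(t)-H(t)\psi(0)\|_2^2\,\frac{\d t}t\le C\cE .$$
For the second term use Plancherel's theorem in $t$. For the third, split the integral at $t=1/\lambda$.

Fix a point of the space. Compare the mean of $\psi$ over $I_i$ with its mean over $[t_i,2t_i]$, through $O(\log N)$ doublings of the interval. The second term above controls the sum of the squared differences. The mean over $[t_i,2t_i]$ is controlled by the third term and by $H^*\psi(0)$, which is bounded in $L^2$ by Stein's theorem \cite{Stein}. Hence
$$\Big\|\sup_i\frac1{|I_i|}\int_{I_i}\psi\,\d t\Big\|_2^2\le C\cE\log N.$$
By the Cauchy--Schwarz inequality, $\cE\le Cm\log N$.

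Let $X$ be the stationary Markov process, and let $s_i$ be independent uniform points of $I_i$. The variable $\sum_i\1_{E_i}(X_{s_i})$ has integral $m$ and second moment at most $m+\cE$. Where it is nonzero, $\max_iH(s_i)f(X_{s_i})\ge e^{-1/2}$. By Doob's inequality for reverse martingales, this event has measure at most $\sqrt e\|f\|_1$. Thus $m^2\le\sqrt e(m+\cE)\|f\|_1$.
\end{proof}

For the lower bounds, we first solve a one-dimensional equation with sources. Let $S_t$ be the Neumann semigroup of $\frac12\partial_x^2$ on $[0,1]$, and let $J$ be large. For $i\in\{0,1\}^J$, put
$$x_i=\sum_ji_j2^{-j},\qquad Q_i=[x_i,x_i+2^{-J}],\qquad T_i=1+\sum_ji_j4^{-j}.$$
Choose smooth functions $\nu_i\ge0$ supported in the interior of $Q_i$, with $\int\nu_i=2^{-J}$ and $|\nu_i'|\le C2^J$. Let
$$\bar u(t)=\sum_{T_i<t}S_{t-T_i}\nu_i.$$

\begin{lemma}\label{cantor}
We have $\bar u(T_i)\ge c\sum_ji_j$ on $Q_i$, and $|\partial_x\bar u|\le C2^J$. Moreover, $\int_0^3|\partial_x\bar u|^2\d t\ge cJ$ on a set of measure at least $c$.
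\end{lemma}
\begin{proof}
Let $i_j=1$, and consider the sources whose indices first differ from $i$ at place $j$. They have total mass $2^{-j}$, lie within $2^{1-j}$ of $Q_i$, and precede $T_i$ by times in $[\frac234^{-j},\frac434^{-j}]$. So they contribute at least $c$ to $\bar u(T_i)$ on $Q_i$.

Let $\rho_i=2^{-J}+|x-x_i|+|t-T_i|^{1/2}$ and $\rho=\min_i\rho_i$. We have $|\partial_xS_{t-T_i}\nu_i|\le C2^{-J}\rho_i^{-2}$, and at most $C2^Jr$ indices satisfy $\rho_i\le r$. Hence $|\partial_x\bar u|\le C/\rho\le C2^J$. For fixed $x$, the set $\{t:\rho\le2^{-j}\}$ has length at most $C4^{-j}$. Therefore $\int_0^3|\partial_x\bar u|^2\d t\le CJ$ for every $x$.

On the other hand, the energy identity gives
$$\int_0^3\|\partial_x\bar u\|_2^2\,\d t=\sum_i\big(2\<\bar u(T_i),\nu_i\>+\|\nu_i\|_2^2\big)-\|\bar u(3)\|_2^2\ge cJ-C.$$
These two estimates imply the last assertion.
\end{proof}

We now imitate the sources by a heat flow. Let $n=2^{24J}$ and $m=n^{40}$. For $(x,z_1,z_2)\in[0,1]\times[0,\infty)^2$, write $\zeta_k=n^{-10}z_k$, and define the convex function
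$$V=2n^{11}(z_1+z_2)+n\big[(\zeta_1-1-x)^+\big]^2+n\big[(\zeta_2-2+x)^+\big]^2.$$
The last two terms hold $x$ in place while $z_1,z_2$ are large, and they vanish when $\zeta_1,\zeta_2\le1$. Let $\fm$ be the probability measure proportional to $(1-V/m)^m$ on the bounded convex set $\{V<m\}$. Let $H(t)$ be the Neumann semigroup of the form $\frac12\int|\nabla F|^2\d\fm$.

\begin{lemma}\label{funnel}
There is $0\le f\in L^2(\fm)$ with $\|f\|_1=1$ such that each of
$$\max_iH(T_i)f\ge cJ\qquad\text{and}\qquad\int_0^3|\partial_xH(t)f|^2\d t\ge cJ$$
holds on a set of $\fm$-measure at least $c$.
\end{lemma}
\begin{proof}
Put $\eta=n^{-1/4}=2^{-6J}$. Let $\pi$ be the law of two independent exponential variables of rate $2n^{11}$. Then $\fm$ is within $C/m$ of $\d x\otimes\pi$ in total variation, and $\fm\{\max\zeta_k\ge1/2\}\le e^{-n}$.

Fix $\theta\in[0,1]$ and $T\in[1,4/3]$. Start the diffusion at $x=\theta$, with $\zeta_1,\zeta_2$ uniformly distributed within $n^{-5}$ of $1+\theta+nT$ and $2-\theta+nT$, respectively. On $\{\max\zeta_k\le2n\}$, its drift differs from $-\frac12\nabla V$ by at most $Cn^{33}/m=Cn^{-7}$. By Girsanov's theorem, we may use the drift $-\frac12\nabla V$ for $t\le3$, at a cost of $Cn^{-7}$ in total variation.

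Then $\zeta_k$ has noise coefficient $n^{-10}$, has drift $-n+O(n^{-17})$, and is reflected at $0$. Outside an event of probability $e^{-n}$, for all $t\le3$,
$$\zeta_k(t)=(\zeta_k(0)-nt)^++O(n^{-5}).$$
With $r=n(T-t)$, the drift of $x$ is therefore
$$n(r+\theta-x)^+-n(r+x-\theta)^++O(n^{-4}).$$
The main term points towards $\theta$, and has size at least $n|x-\theta|$ for $t\le T$. It\^o's formula gives $\E|x-\theta|^2\le C/n$ at time $T+3/n$.

From that time on, the coordinates are independent reflected diffusions. Each $z_k$ couples with a stationary copy within time $1/n$, except with probability $e^{-n}$. Consequently, for $T+n^{-1/2}\le t\le3$, the law of the process is within $C\eta$ of $(S_{t-T}\delta_\theta)\otimes\pi$ in total variation. For $t\le T$, the process lies in $\{\zeta_1\ge1/2\}$ except with probability $C\eta$.

Let $f_i$ be the initial density obtained by taking $T=T_i$ and integrating $\theta$ against $\nu_i$. Put $f=\sum_if_i$, $u_i=H(t)f_i$ and $\phi_i=S_{t-T_i}\nu_i$. We have shown that
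\begin{equation}\label{approx}
\int\log(1+u_i(T_i))\,\d\fm\le C\eta,\qquad\|u_i(t)-\phi_i(t)\|_{L^1(\fm)}\le C\eta\quad(T_i+n^{-1/2}\le t\le3).
\end{equation}
Distinct $T_i$ differ by at least $4^{-J}\ge n^{-1/2}$. So $H(T_i)f\ge\bar u(T_i)-1$ for all $i$, outside a set of measure $C4^J\eta$. The first assertion follows from Lemma \ref{cantor}.

For the second, let $v$ be a nonnegative solution on $[0,T]$, $T\le3$, with $\int\log(1+v(T))\d\fm\le C\eta$. The integral $\int\log(1+v(t))\d\fm$ is nondecreasing in $t$. Together with \eqref{diss}, this shows that $|\nabla v|\le2^{-J-2}$ outside a space-time set of measure $C4^J\eta$. By \eqref{approx}, this applies to $u_i$ on $[0,T_i]$. It also applies to the solutions started at time $t_i=T_i+n^{-1/2}$ from $(u_i(t_i)-\phi_i(t_i))^\pm$.

The remaining part of $u_i$ is $v_i=H(t-t_i)\phi_i(t_i)$. The function $\phi_i$ solves the same equation up to the error $\frac12\partial_x\phi_i\,\partial_x\log(1-V/m)^m$. This error is supported in $\{\max\zeta_k\ge1\}$ and has $L^1(\fm)$ norm at most $e^{-n}$. Since $v_i,\phi_i\le C$, the energy identity gives $\int_{t_i}^3\|\nabla(v_i-\phi_i)\|_2^2\,\d t\le Ce^{-n}$.

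Summing over $i$, we get $|\partial_xH(t)f-\partial_x\bar u|\le1$ outside a space-time set of measure $C8^J\eta$. This set contributes at most $C32^J\eta=C2^{-J}$ to $\iint|\partial_x\bar u|^2$. Lemma \ref{cantor} now gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Only the lower bounds remain. Write $p=(x,z_1,z_2)$. For $s>0$, the set
$$\Omega_s=\{(p,y)\in\R^3\times\R^m:\ 0<x<1,\ z_1,z_2>0,\ |y|<s(1-V(p)/m)\}$$
is bounded and convex. Its normalized volume projects onto $\fm$.

After rescaling $y$, its Neumann form becomes $\frac12\int_{\Omega_1}(|\nabla_pF|^2+s^{-2}|\nabla_yF|^2)$. As $s\downarrow0$, these forms increase to the form of $H(t)$ on the functions independent of $y$. By the monotone convergence theorem for closed forms \cite{Simon}, the solutions with initial value $f(p)$ converge in $L^2$ to $H(t)f$ for each $t$. The energy identity and weak lower semicontinuity then show that their $p$-gradients converge in $L^2((0,3)\times\Omega_1)$.

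So the conclusions of Lemma \ref{funnel} hold on $\Omega_s$ for small $s$, with smaller $c$. Its dimension is $m+3=2^{960J}+3$. Products with cubes give the intermediate dimensions.
\end{proof}

\section{Proof of Proposition \ref{convex}}

Let $q(I,s,z)$ be the probability that some descendant leaf stops in its set, for a particle with label $I$ at position $z$ at time $s$. Translating the whole process and using \eqref{C}, we find, for $\lambda\ge|D|^2$ and $\beta_1,\beta_2\in(0,1]$,
\begin{equation}\label{Cq}
q(I,s,z)\le q(I,s,z+\beta_1D+\lambda\mathbf e)+q(I,s,z-\beta_2D+\lambda\mathbf e).
\end{equation}
For $s<1$, put $w=-\log(1-q)\in(0,\infty)$. Between splits, $\partial_sw+\frac12\Delta w=\frac12|\nabla w|^2$. At a split, $w$ is the sum of the values for the two children.

Fix a starting label, time and position with $w<1$. The starting time is denoted by $s_0$, and all time integrals begin there. Under $\P$, let $Z$ be a Brownian motion, and let the label $I_s$ pass to an independent uniformly chosen child at each split. Let $j_s$ count the splits. Put
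\begin{gather*}
w_s=w(I_s,s,Z_s),\qquad Y_s=\log w_s,\qquad V_s=\nabla\log w(I_s,s,Z_s),\\
\cL_s=\tfrac12\int^sw|V|^2\,\d r,\qquad\Lambda_s=2^{j_s}e^{-\cL_s}w_s/w_{s_0}.
\end{gather*}
Let $\tau$ be the first time at which $w_s=1$. The jumps of $w_s$ are downward. By It\^o's formula, $\Lambda$ stopped at $\tau$ is a bounded martingale. It tends to $0$ if $\tau$ does not occur before time $1$. So $\Q=\Lambda_\tau\P$ is a probability measure under which $\tau<1$.

Under $\Q$, the process up to $\tau$ is strong Markov. It chooses each child with probability $\pi$ equal to that child's share of $w$. Between splits, for a $\Q$-Brownian motion $B$,
\begin{equation}\label{Y}
\d Z=V\d s+\d B,\qquad\d Y=\<V,\d B\>+\tfrac12(1+w)|V|^2\d s.
\end{equation}
The aim is to show that $\cL$ is small until $w$ reaches a small absolute level.

For an integer $h\ge1$, define
$$A_s=\int^s\1_{\{Y\ge-h\}}|V|^2\d r,\qquad\bar A_s=\int^s\min(1,e^{Y+3h})|V|^2\d r .$$
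Let $b$ be the first time at which $A=4h^5$, or $\bar A=h^6$, or $Y\ge-2\sqrt h$. Let $\mathcal G=\{A_b=4h^5\}$. Let $\mathcal V$ be the event that $Y\ge-2\sqrt h$ at some time when $A\le h^7$.

\begin{lemma}\label{shift}
There is an absolute $h_0$ such that $\Q(\mathcal G)\le h^{-1}+h^8\Q(\mathcal V)$ for all $h\ge h_0$ and all starting states.
\end{lemma}
\begin{proof}
We may assume that $Y_{s_0}<-2\sqrt h$. All estimates below are for large $h$.

(1) \emph{The perturbation.} Let $\phi$ be piecewise linear, with values $0,1,-1,0$ at $0,h^5,3h^5,4h^5$. For an integer $k$ with $|k|\le h$, put
$$\theta^k_s=\1_{\{s\le b,\ Y_s\ge-h\}}\big(k\phi'(A_s)V_s+4h^{-3}\mathbf e\big),\qquad Z^k_s=Z_s+\int^s\theta^k\d r .$$
Then
\begin{equation}\label{theta}
\int|\theta^k|^2\d r\le9h^{-3},\qquad\Big|\int^s\<\theta^k,V\>\d r-k\phi(A_s)\Big|\le8h^{-1/2}\quad(s\le b).
\end{equation}
We have $Z_b^k=Z_b+(k/h)D+\lambda\mathbf e$, where
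$$D=h\int^b\1_{\{Y\ge-h\}}\phi'(A)V\d r,\qquad\lambda=4h^{-3}\int^b\1_{\{Y\ge-h\}}\d r.$$
By the Cauchy--Schwarz inequality, $|D|^2\le\lambda$.

The function $m(k)=\sup_{s\le b}(Y_s+k\phi(A_s))$ is $1$-Lipschitz, and $m(0)\le-2\sqrt h$. On $\mathcal G$ we have $m(\pm h)\ge0$, because $A$ increases only where $Y\ge-h$. So there are a positive and a negative integer $k$ with $m(k)\in[-\sqrt h-1,-\sqrt h]$. By \eqref{Cq}, one of the two also satisfies $w(I_b,b,Z_b^k)\ge w_b/4$. Let $\mathcal G_k\subset\mathcal G$ be the event that $k$ has both properties. Then $\mathcal G=\bigcup_k\mathcal G_k$.

(2) \emph{The likelihood ratio.} Fix $k$, write $\theta=\theta^k$, and use primes for quantities evaluated along $(I,Z^k)$. Let
\begin{gather*}
G_s=\exp\Big(-\int^s\<\theta,\d Z\>-\tfrac12\int^s|\theta|^2\d r\Big),\qquad M_s=\int^s\<\theta,\d B\>,\\
R_s=G_se^{\cL_s}w_s'/w_s,\qquad U=V'-V-\theta .
\end{gather*}
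By It\^o's formula, $Re^{-\cL'}=G\Lambda'/\Lambda$ is the stochastic exponential of $\int\<U,\d B\>$, multiplied by $\pi'/\pi$ at each split. The sum of $\sqrt{\pi\pi'}$ over the two children is at most $1$. Hence
$$\big(R_se^{-\cL_s'}\big)^{1/2}\exp\Big(\tfrac18\int^s|U|^2\d r\Big)$$
is a $\Q$-supermartingale on $[s_0,b]$, starting from $1$.

Let $\beta$ be the minimum of $b$ and the first time at which $Y+k\phi(A)\ge1-\sqrt h$, or $|M|\ge1/2$, or $R\ge h^6$. Note that $\cL_b\le e^{-2\sqrt h}\bar A_b\le1$. By \eqref{theta}, for $s\le\beta$,
\begin{equation}\label{levels}
|\log G_s+k\phi(A_s)|\le1,\qquad|Y_s'-Y_s-k\phi(A_s)-\log R_s|\le2 .
\end{equation}
So $w'\le\eta\min(1,e^{Y+3h})$ before $\beta$, with $\eta=e^3h^6e^{-\sqrt h}$. Since $V'=U+V+\theta$, the increment of $\cL'$ over any subinterval of $[s_0,\beta]$ is at most
\begin{equation}\label{loss}
\eta\int|U|^2\d r+2\eta(h^6+1)\le\tfrac18\int|U|^2\d r+1,
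\end{equation}
with the integrals taken over that subinterval.

Each of the following three events therefore has $\Q$-probability at most $Ch^{-3}$:
\begin{itemize}
\item $\sup|M|\ge1/2$;
\item $R_s^{1/2}\exp(\frac1{16}\int^s|U|^2\d r)\ge h^3$ for some $s\le\beta$;
\item $R_s\le h^{-6}$ for some $s\le\beta$, and $R_\beta\ge1/12$.
\end{itemize}
The first bound follows from \eqref{theta}. The other two follow from \eqref{loss} and the maximal inequality for the supermartingale. For the third, start it at the first time when $R\le h^{-6}$.

(3) \emph{The perturbed path belongs to $\mathcal V$.} Work on $\mathcal G_k$, outside these three events. Then $\beta=b$. Since $\phi(A_b)=0$, we have $R_b\ge1/(4e)>1/12$. Thus $h^{-6}<R<h^6$ on $[s_0,b]$, and $\int^b|U|^2\d r\le96\log h$. The left side of \eqref{loss} gives $\cL_b'\le1$.

By \eqref{levels}, $|Y'-Y-k\phi(A)|\le7\log h$. So $Y'$ first reaches $-2\sqrt h$ at a time $\rho\le b$. Moreover, $Y'\ge-h$ implies $Y\ge-3h$. Hence
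$$A_b'\le2\int^b|U|^2\d r+4\bar A_b+4\int|\theta|^2\d r\le h^7.$$
Thus $\mathcal V'$ occurs.

By Girsanov's theorem, $(I,Z^k)$ has law $\P$ under $G_1\P$. Therefore
$$\Q(\mathcal V)\ge\E_\P[G_\rho\Lambda'_\rho;\,\mathcal V',\,\rho\le b]=\E_\Q[R_\rho e^{-\cL'_\rho};\,\mathcal V',\,\rho\le b]\ge\frac{\Q(\mathcal G_k)-Ch^{-3}}{eh^6}.$$
Summing over $k$ proves the lemma.
\end{proof}

Let $\zeta$ be the minimum of $\tau$ and the first time at which $\cL=1$. Put
$$T(h)=\E_\Q\int^\zeta\1_{\{Y\ge-h\}}|V|^2\d r.$$

\begin{lemma}\label{occupation}
For all integers $h\ge1$ and all starting states, $T(h)\le Ch^{40}$.
\end{lemma}
\begin{proof}
The definition of $\zeta$ gives $T(h)\le2e^h$. The mean downward jump of $Y$ at a split is at most $\log2$. So \eqref{Y}, applied from the first time at which $Y\ge-h$, gives $T(h)\le2h+2J$. Hence $T(h)/h^{40}$ attains its maximum at some integer $h$. By the first bound, we may assume that this $h$ exceeds any given absolute constant. Put $h'=\lceil3\sqrt h\rceil$. By maximality,
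$$\E_\Q\bar A_\zeta\le\sum_{i\ge0}e^{-i}T(3h+i+1)\le CT(h),\qquad T(h')\le4^{40}h^{-20}T(h).$$

Cut time into consecutive blocks, in each of which $A$ increases by $4h^5$. A block is \emph{complete} if it ends by time $\zeta$. Let $K$ be the number of complete blocks in which $Y\ge-2\sqrt h$ at some time. Such a block either stays in $\{Y\ge-h'\}$, or contains a crossing of $(-h',-2\sqrt h)$ in one direction or the other.

Take a smooth nondecreasing $\chi$ that rises from $0$ to $1$ on this interval, with $|\chi'|,|\chi''|\le1$. By \eqref{Y}, the drift of $\chi(Y)$ is at most $2|V|^2\1_{\{Y\ge-h'\}}$, and its jumps are nonpositive. Integrate from each time at which $\chi(Y)=0$ until $\chi(Y)=1$ or time $\zeta$. This shows that the mean number of upcrossings is at most $2T(h')$. The number of downcrossings exceeds that of upcrossings by at most one. Hence $\E_\Q K\le1+5T(h')$.

Apply Lemma \ref{shift} at the start of each block that begins before $\zeta$, and sum. There are at most $1+A_\zeta/(4h^5)$ such blocks, and at least $A_\zeta/(4h^5)-1$ of them are complete. The event $\mathcal G$ occurs for all but at most $K+\bar A_\zeta/h^6$ complete blocks. If $\mathcal V$ occurs for a block, then one of the $h^2$ blocks starting with it is counted by $K$ or is not complete. So $\mathcal V$ occurs at most $h^2(1+K)$ times. Consequently,
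$$\frac{T(h)}{4h^5}-1-\E_\Q K-\frac{CT(h)}{h^6}\le\frac1h\Big(1+\frac{T(h)}{4h^5}\Big)+h^{10}(1+\E_\Q K).$$
For large $h$ this gives $T(h)\le h^{16}(1+T(h'))\le h^{16}+T(h)/2$. So the maximum of $T(h)/h^{40}$ is at most $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{convex}]
By Lemma \ref{occupation}, there is an absolute integer $h_1\ge1$ such that $\frac12\sum_{h\ge h_1}e^{-h}T(h+1)\le1/10$ for every starting state. Let $\tau_1$ be the first time at which $Y\ge-h_1$. Then $\Q(\cL_{\tau_1}\ge1)\le1/10$. By the strong Markov property, $\Q(\cL_{\tau_1}\ge i)\le10^{-i}$, so that $\E_\Q e^{\cL_{\tau_1}}\le4$.

Start at the root, at a point $z$. If $w_0\ge e^{-h_1}$, there is nothing to prove. Otherwise, consider a path $Z$ with $Z_1\in F_a$. Almost surely $q\to1$ along the ray to $a$, so $\tau_1<1$ on this ray. Given $Z$, the label follows this ray through its first $j$ splits with $\P$-probability $2^{-j}$. Therefore
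$$\P\Big(Z_1\in\bigcup_aF_a\Big)\le\E_\P[2^{j_{\tau_1}};\tau_1<1]=e^{h_1}w_0\,\E_\Q e^{\cL_{\tau_1}}\le8e^{h_1}q_{I_0}(z).\qedhere$$
\end{proof}

\section{Proof of Proposition \ref{capacity}}

In this section, $\|\cdot\|$ and $\<\cdot,\cdot\>$ refer to $L^2(\bP)$ or $L^2(\R^n)$. We read $X$ backwards, so that $r$ in $X_r$ is the remaining time. Let $\bE_r$ be conditional expectation given $(X_s)_{s\ge r}$; thus $\bE_r\psi(X_0)=P_r\psi(X_r)$. Put $r_I=0$ if $I$ is a leaf and $r_I=|I|/2$ otherwise, and let $\beta_I=X_{r_I}-X_{|I|}$. Terms involving the children of a leaf are understood to be zero.

For a family of nonnegative variables $\xi_a\in L^2(\bP)$, define
$$\theta_I=\bE_{|I|}\sum_{a\subset I}\xi_a,\qquad\theta_I^+=\bE_{r_I}\sum_{a\subset I}\xi_a,\qquad\delta_I=\theta_I^+-\theta_I.$$
For a node that is not a leaf, $\theta_I^+=\theta_{I'}+\theta_{I''}$. So orthogonality gives
\begin{equation}\label{treeenergy}
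\cT(\xi):=\|\theta_{I_0}\|^2+\sum_I\|\delta_I\|^2=\sum_a\|\xi_a\|^2+2\sum_I\<\theta_{I'},\theta_{I''}\>.
\end{equation}
We need the following Hardy inequality on the tree. The factor $2^{-1/2}$ in it is critical, and this is the reason for the first hypothesis.

\begin{lemma}\label{treehardy}
Let $x_I,b_I\ge0$ be random variables such that
\begin{align*}
x_I&\le|I|^{-1/2}\sup_{|v|=1}\bE_{|I|}\Big[\big|v\cdot(X_0-X_{|I|})\big|\sum_{a\subset I}\xi_a\Big],\\
x_I&\le b_I+2^{-1/2}\bE_{|I|}(x_{I'}+x_{I''}).
\end{align*}
Then $\sum_I\|x_I\|^2\le C\cT(\xi)+C\sum_I\|b_I\|^2$.
\end{lemma}
\begin{proof}
Let $K$ range over the descendants of $I$ of relative generation $k$, and put $d_{I,k}^2=\sum_K\bE_{|I|}\delta_K^2$. Then
$$\sum_K\bE_{|I|}\theta_K^+=\theta_I,\qquad\sum_K\bE_{|I|}(\theta_K^+)^2\le\theta_I^2+\sum_{i\le k}d_{I,i}^2.$$
Split according to whether $|v\cdot\beta_K|\le(k+1)|K|^{1/2}$. The Cauchy--Schwarz inequality and the Gaussian tail bound give
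$$\sum_K\bE_{|I|}\big[\theta_K^+|v\cdot\beta_K|\big]\le C(2^{-k}|I|)^{1/2}\Big((k+1)\theta_I+\sum_{i\le k}d_{I,i}\Big).$$
Summing over $k$, we get $x_I\le C\theta_I+y_I$, where $y_I=C\sum_i2^{-i/2}d_{I,i}$ and $\sum\|y_I\|^2\le C\cT(\xi)$. Hence
$$x_{I'}+x_{I''}\le\max(x_{I'},x_{I''})+C\min(\theta_{I'},\theta_{I''})+y_{I'}+y_{I''}.$$
Insert this in the second hypothesis, and take norms in $\ell^2(L^2)$. The maximum is absorbed by the left side, and the minimum is controlled by \eqref{treeenergy}.
\end{proof}

Define $\sigma_a$ by $\sigma_a(X_0)=\bE[\xi_a|X_0]$, and put $\sigma_I=\sum_{a\subset I}\sigma_a$. Let $\cT(\sigma)$ be the quantity \eqref{treeenergy} for the family $\sigma_a(X_0)$. By Plancherel's theorem,
\begin{equation}\label{leafenergy}
\sum_I|I|\|\nabla P_{|I|}\sigma_I\|^2\le2\cT(\sigma)\le C\Big(\|P_{|I_0|}\sigma_{I_0}\|^2+\sum_a\|\sigma_a\|^2+\sum_{I\text{ not a leaf}}|I|\|\nabla P_{|I|/2}\sigma_I\|^2\Big).
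\end{equation}

\begin{lemma}\label{project}
$\cT(\sigma)\le C\cT(\xi)$.
\end{lemma}
\begin{proof}
(1) Let $\varrho_I(X_{|I|})=\bE[\theta_I|X_{|I|}]$. For $I$ not a leaf, put $r=|I|/2$ and $e_I^2=\|\varrho_I\|^2-\|P_r\varrho_I\|^2$. We have
$$(\varrho_{I'}+\varrho_{I''})(X_r)=P_r\varrho_I(X_r)+\bE[\delta_I|X_r].$$
Also $\<P_r\varrho_I(X_r),\delta_I\>\le e_I\|\delta_I\|$, since we may subtract $P_{2r}\varrho_I(X_{2r})$ from the first factor. Hence
$$\|\varrho_{I'}\|^2+\|\varrho_{I''}\|^2\le\|\varrho_I\|^2-\tfrac12e_I^2+3\|\delta_I\|^2.$$
Telescoping gives $\sum e_I^2\le C\cT(\xi)$.

(2) The vectors $D_I=\bE_{|I|}[(X_0-X_{|I|})\sum_{a\subset I}\xi_a]$ satisfy
$$D_I=\bE_{|I|}(\delta_I\beta_I+D_{I'}+D_{I''}).$$
By Bessel's inequality, $\|\bE_{|I|}(\delta_I\beta_I)\|\le|I|^{1/2}\|\delta_I\|$. Lemma \ref{treehardy}, applied to $x_I=|I|^{-1/2}|D_I|$, gives $\sum\|x_I\|^2\le C\cT(\xi)$.

(3) For a test function $\psi$, write $\psi_r=P_r\psi(X_r)$ and $\nabla\psi_r=\nabla P_r\psi(X_r)$. By orthogonality of martingale increments,
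$$\<\sigma_I,\psi\>-\<\varrho_I,P_{|I|}\psi\>=\sum_{K\subseteq I}\<\delta_K,\psi_{r_K}-\psi_{|K|}\>.$$
The $L^2$ norm of the Hessian of $\psi$ equals $\|\Delta\psi\|$. So It\^o's isometry gives
$$\|\nabla\psi_r-\nabla\psi_s\|\le|r-s|^{1/2}\|\Delta\psi\|,\qquad\|\psi_{r_K}-\psi_{|K|}-\beta_K\cdot\nabla\psi_{|K|}\|\le|K|\|\Delta\psi\|.$$
For the linear terms, summation by parts gives
$$\sum_{K\subseteq I}\<\delta_K\beta_K,\nabla\psi_{|K|}\>=\<D_I,\nabla\psi_{|I|}\>+\sum_{K\subsetneq I}\<D_K,\nabla\psi_{|K|}-\nabla\psi_{2|K|}\>.$$
Thus
$$\big|\<\sigma_I-P_{|I|}\varrho_I,\psi\>\big|\le c_I\big(|I|^{1/2}\|\nabla\psi\|+|I|\|\Delta\psi\|\big),\qquad c_I=\sum_{K\subseteq I}\frac{|K|}{|I|}\big(\|\delta_K\|+\|x_K\|\big).$$
The Cauchy--Schwarz inequality in each generation shows that $\sum c_I^2\le C\cT(\xi)$. By duality,
$$|I|^{1/2}\|\nabla P_{|I|/2}\sigma_I\|\le C(e_I+c_I),\qquad\|P_{|I_0|}\sigma_{I_0}\|\le\|\theta_{I_0}\|+Cc_{I_0}.$$
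Since $\|\sigma_a\|\le\|\xi_a\|$, the lemma follows from \eqref{leafenergy}.
\end{proof}

\begin{lemma}\label{heatenergy}
$\big\|\sum_a\sigma_a(X_{t_a})\big\|^2\le C\cT(\sigma)$.
\end{lemma}
\begin{proof}
Let $\tau_I=|I|^{-1}\sum_{a\subset I}(t_a-t_I)\sigma_a$. Then $0\le\tau_I\le\sigma_I$ and $\tau_I=\frac12(\tau_{I'}+\tau_{I''}+\sigma_{I''})$. Apply Lemma \ref{treehardy} to the family $\sigma_a(X_0)$, with
$$x_I=|I|^{1/2}|\nabla P_{|I|}\tau_I|(X_{|I|}),\qquad b_I=|I|^{1/2}|\nabla P_{|I|}\sigma_{I''}|(X_{|I|}).$$
Its first hypothesis holds by Gaussian integration by parts. With \eqref{leafenergy}, we obtain
\begin{equation}\label{ramps}
\sum_I|I|\big(\|\nabla P_{|I|}\sigma_I\|^2+\|\nabla P_{|I|}\tau_I\|^2\big)\le C\cT(\sigma).
\end{equation}

Fix a frequency $\omega\ne0$ and put $\lambda=|\omega|^2/2$. Hats denote unitary Fourier transforms evaluated at $\omega$. The quantity to be bounded is the integral over $\omega$ of
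$$E=\sum_a\overline{\psi(t_a)}\,\hat\sigma_a,\qquad\text{where }\psi(t)=\sum_ae^{-\lambda|t-t_a|}\hat\sigma_a.$$
Here $\int_\R(|\psi'|^2+\lambda^2|\psi|^2)=2\lambda E$ and $|\psi|^2\le E$. Let $\ell$ be the largest length of a node with $\lambda\ell\le1$, or the length of a leaf if there is none. Then $\ell=|I_0|$ or $\lambda\ell\ge1/2$, so $\sum_{|I|=\ell}|\psi(t_I)|^2\le CE$.

Put $s_I(t)=\sum_{a\subset I,\,t_a>t}\hat\sigma_a$. Then $E=\sum_{|I|=\ell}\big(\overline{\psi(t_I)}\hat\sigma_I+\int_I\overline{\psi'}s_I\big)$, and hence
$$E\le C\sum_{|I|=\ell}\Big(|\hat\sigma_I|^2+\lambda\int_I|s_I|^2\d t\Big).$$
The function $s_I$ is constant on leaves and has mean $\hat\tau_I$. For $K\subseteq I$, its means over $K'$ and $K''$ differ by $\hat\tau_{K'}+\hat\sigma_{K''}-\hat\tau_{K''}$. Expanding it in the Haar basis, we get
$$E\le C\Big(\1_{\{\lambda|I_0|\le1\}}|\hat\sigma_{I_0}|^2+\sum_a|\hat\sigma_a|^2+\sum_{\lambda|K|\le1}\lambda|K|\big(|\hat\sigma_K|^2+|\hat\tau_K|^2\big)\Big).$$
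Integrate over $\omega$, and use \eqref{treeenergy} and \eqref{ramps}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{capacity}]
Let $m=\int q_{I_0}<\infty$. Define
$$\alpha_{I_0}=1,\qquad\alpha_{I'}=\alpha_I,\qquad\alpha_{I''}=\alpha_I\big(1-q_{I'}(X_{|I|/2})\big),\qquad\xi_a=\alpha_a\1_{F_a}(X_0).$$
By \eqref{rec}, $\theta_I=\alpha_Iq_I(X_{|I|})$. In particular $\sum_a\int\sigma_a=m$, and $\sigma_a$ vanishes outside $F_a$.

Since $\theta_{I'}=\alpha_I-\alpha_{I''}$, telescoping gives $\sum_{I:\,I''\supseteq a}\theta_{I'}\le1$ for every leaf $a$. Hence $\sum_I\<\theta_{I'},\theta_{I''}\>\le m$, and $\cT(\xi)\le3m$ by \eqref{treeenergy}. By Lemmas \ref{project} and \ref{heatenergy},
$$m^2=\Big(\bE\sum_a\sigma_a(X_{t_a})\Big)^2\le Cm\,\bP(X_{t_a}\in F_a\text{ for some }a).\qedhere$$
\end{proof}

\end{document}
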